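\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,cite}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\Q}{\mathcal Q}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Scattering for Supercritical gKdV]{Scattering at Every Subcritical Regularity for Defocusing Supercritical Generalized KdV Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing $L^2$-supercritical generalized Korteweg-de Vries equations are globally well-posed and scatter in $H^s(\R)$ for every $s$ above the scaling exponent $s_k$, for data of any size. The same holds in $H^{s_k}(\R)$ under a condition on the data that is weaker than any gain of derivatives.
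\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real solutions of the defocusing generalized Korteweg-de Vries (gKdV) equation
\begin{equation}\label{gkdv}
\left\{\begin{array}{ll}
\partial_t u+\partial_x^3u-\partial_x(u^{k+1})=0, & x\in\R,\ t\in\R,\\
u(x,0)=u_0(x),
\end{array}\right.
\end{equation}
where $k>4$ is an even integer. The equation is invariant under
\begin{equation}\label{scaling}
u(x,t)\mapsto\lambda^{2/k}u(\lambda x,\lambda^3t),\qquad\lambda>0,
\end{equation}
and this map preserves the norm of $\dot H^{s_k}(\R)$, where $s_k=\frac12-\frac2k$. Kenig, Ponce and Vega \cite{KPV93} proved local well-posedness in $H^s(\R)$ for all $s\ge s_k$, and global existence for small data in $\dot H^{s_k}(\R)$; see also Farah and Pastor \cite{FPa}.

Smooth solutions conserve
\begin{align*}
\text{(Mass)}\quad&\mathcal M[u]=\int u^2\,dx,\\
\text{(Energy)}\quad&\E[u]=\int e(u)\,dx,\qquad e(u)=\frac12u_x^2+\frac1{k+2}u^{k+2}.
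\end{align*}
If $s_k\le s<1$, the mass is too weak to continue an $H^s$ solution and the energy may be infinite. The basic problem is to decide what large solutions do in this range.

For the focusing equation, Farah and Pigott \cite{FPi} studied this problem in $\dot H^{s_k}(\R)$ through a nonlinear profile decomposition. They proved that a blow-up solution must concentrate if its critical norm stays close to the small data threshold. For the defocusing equation one expects that there is no blow-up at all, and that every solution scatters. Farah, Linares and Pastor \cite{FLP} proved global well-posedness for
\[
s>\frac{4(k-1)}{5k},
\]
and Farah, Linares, Pastor and Visciglia \cite{FLPV} proved scattering in $H^1(\R)$ by concentration-compactness. To our knowledge these are the best results available for \eqref{gkdv}. For $k=6$ they require $s>2/3$ and $s\ge1$, while $s_k=1/6$. Scattering in $H^1(\R)$ below the ground state has recently been obtained for the focusing equation \cite{Foc}. In the critical case $k=4$, where the mass is scale invariant, Dodson \cite{D17} proved that all $L^2$ solutions of \eqref{gkdv} scatter.

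Our first result covers the whole subcritical range. We write $V(t)=e^{-t\partial_x^3}$ for the Airy evolution.

\begin{theorem}\label{main}
Let $k>4$ be even, $s_k<s\le1$ and $u_0\in H^s(\R)$. Then the solution $u$ of \eqref{gkdv} is global and bounded in $H^s(\R)$, and there exist $u^\pm\in H^s(\R)$ such that
\[
\lim_{t\to\pm\infty}\|u(t)-V(t)u^\pm\|_{H^s}=0.
\]
Moreover, for some $C=C(k,s)$,
\begin{equation}\label{poly}
\int_\R\int_\R u^{k+2}\,dx\,dt\le C(1+\|u_0\|_{H^s})^C.
\end{equation}
\end{theorem}

The polynomial bound \eqref{poly} seems to be new even for $s=1$. The same proof gives a result at the critical regularity itself. To state it, set
\[
\Theta_N(u_0)=\Big(\int\min\{1,|\xi|/N\}^{2-2s_k}\,|\xi|^{2s_k}|\widehat{u_0}(\xi)|^2\,d\xi\Big)^{1/2}.
\]
For every $u_0\in H^{s_k}(\R)$ we have $\Theta_N(u_0)\to0$ as $N\to\infty$. If $s_k<s\le1$, then
\begin{equation}\label{thetas}
\Theta_N(u_0)\lesssim N^{-(s-s_k)}\|u_0\|_{\dot H^s}.
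\end{equation}
A much slower decay, along a single sequence of scales, is enough.

\begin{theorem}\label{endpoint}
Let $k>4$ be even. There exists $A=A(k)$ with the following property. If $u_0\in H^{s_k}(\R)$ and
\begin{equation}\label{dini}
\liminf_{N\to\infty}e^{A\sqrt{\log N}}\,\Theta_N(u_0)=0,
\end{equation}
then the solution of \eqref{gkdv} is global, bounded in $H^{s_k}(\R)$, and scatters in $H^{s_k}(\R)$ in both time directions.
\end{theorem}

\begin{remark}
Neither theorem assumes a bound on the critical norm of the solution. Thus they exclude blow-up of Type II, in the sense of \cite{FPi}, as well as blow-up with unbounded critical norm. We do not know how to remove \eqref{dini}. The defocusing sign is essential in our proof, and we do not settle whether the focusing equation has Type II solutions.
\end{remark}

The proof has two parts. In the first we show that the energy below a frequency $N$ is almost conserved, with an error that is extremely insensitive to the size of the solution. The difficulty is that $\int u^k\,dx$ is not controlled by the energy. High frequency waves may therefore undergo large phase shifts, and we cannot treat them as perturbations of Airy waves. We use instead interaction Morawetz identities for frequency localized densities. After a division of symbols, their errors at frequency $N$ are bounded by a small multiple of the same Morawetz quantities at frequencies above $N/L$, with $L$ fixed. If the high frequencies have critical size $\ep$, this can be iterated about $\log(1/\ep)$ times and gains a factor $e^{-c\log^2\ep}$.

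In the second part we prove the polynomial bound which that factor has to beat. A localized form of Tao's monotonicity formula \cite{T07} shows that, in a time interval of length $\ell$, the solution is large during a time of order at most $\ell^{1/3}$. Since $1/3$ is less than the dispersive exponent $1/2$, the remote past cannot produce new concentrations.

Several of the tools come from earlier work. Truncated energies, and their combination with an interaction Morawetz estimate, are due to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT1,CKSTT2}. The use of density-flux identities, division of symbols and translation invariant bilinear estimates follows Ifrim and Tataru \cite{IT}, and builds on Planchon and Vega \cite{PV}. Frequency envelopes come from Tao \cite{T01}. The induction on frequency is in the spirit of Dodson's long time Strichartz estimates \cite{D12}, which he used in \cite{D19} to treat all subcritical regularities for certain radial Schr\"odinger equations. Tao's formula was first turned into an interaction estimate in \cite{D17}. The splitting into remote and recent past goes back to Morawetz and Strauss \cite{MS}; see also \cite{DM}.

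\subsection{Organization}
Section \ref{notation} fixes the notation, and Section \ref{lwp} collects the linear estimates and the local theory. The two parts of the proof are carried out in Sections \ref{high} and \ref{polysec}. Theorems \ref{main} and \ref{endpoint} are deduced in Section \ref{scat}.

\section{Notation}\label{notation}

We write $a\lesssim b$ if $a\le Cb$, and $a\sim b$ if $a\lesssim b\lesssim a$. Unless stated otherwise, constants depend only on $k$. We set $\langle t\rangle=(1+t^2)^{1/2}$ and $\tau_hg(x)=g(x+h)$. The Fourier multiplier with symbol $m$ is $m(D)$, and $D_x^s$ has symbol $|\xi|^s$.

The letters $N,N_0,N_1,K,K_1,L$ denote elements of $2^{\mathbb Z}$. Fix an even $\varphi\in C_c^\infty(-2,2)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$. We put
\[
u_{\le N}=P_{\le N}u=\varphi(D/N)u,\qquad u_N=P_Nu=u_{\le N}-u_{\le N/2},\qquad u_{>N}=u-u_{\le N}.
\]
For a time interval $J$ we write
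\[
\|u\|_{S(J)}=\|u\|_{L_x^{5k/4}L_t^{5k/2}(\R\times J)},\qquad Z(J)=\int_J\int_\R u^{k+2}\,dx\,dt.
\]

For $b\in C_c^\infty(\R^n)$ we define
\[
b[u](x)=(2\pi)^{-n}\int_{\R^n}b(\xi)\,e^{ix(\xi_1+\dots+\xi_n)}\prod_{j=1}^n\widehat u(\xi_j)\,d\xi .
\]
This is unchanged if $b$ is symmetrized. If $m_j\in C_c^\infty(\R)$ equals one on the $j$-th projection of $\supp b$, then
\begin{equation}\label{kernel}
b[u]=\int_{\R^n}\check b(y)\prod_{j=1}^n\tau_{-y_j}m_j(D)u\,dy,\qquad \check b\in L^1(\R^n).
\end{equation}

\section{Review of the Local Well-Posedness Theory}\label{lwp}

\begin{lemma}\label{linear}
The following estimates hold.
\begin{itemize}
\item[$(i)$] $\|V(t)g\|_{L^6_tL^\infty_x}+\|V(t)g\|_{L^5_xL^{10}_t}+\|D_x^{-1/4}V(t)g\|_{L^4_xL^\infty_t}\lesssim\|g\|_{L^2}$.
\item[$(ii)$] $\|V(t)g\|_{S(\R)}\lesssim\|g\|_{\dot H^{s_k}}$.
\item[$(iii)$] $\|V(t)\partial_xP_{\le N}g\|_{L^\infty}\lesssim N^2\langle t\rangle^{-1/2}\|g\|_{L^1}$ for $N\ge1$.
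\end{itemize}
\end{lemma}

\begin{proof}
See \cite{KPV91,KPV93} for $(i)$ and \cite[Lemma 2.5]{FPa} for $(ii)$. By van der Corput's lemma, the kernel of $V(t)\partial_xP_{N'}$ is $O(\min\{N'^2,N'^{1/2}|t|^{-1/2}\})$. Summing over $N'\le N$ gives $(iii)$.
\end{proof}

The next result is the standard local theory of \cite{KPV93,FPa}; see also \cite[Section 3]{FPi}. Parts $(i)$ and $(ii)$ hold for either sign of the nonlinearity. They rest on the estimate
\[
\|D_x^s(u^{k+1})\|_{L^1_xL^2_t}\lesssim\|u\|_S^k\|D_x^su\|_{L^5_xL^{10}_t},\qquad 0\le s\le1 .
\]

\begin{theorem}[Local Theory]\label{local}
\leavevmode
\begin{itemize}
\item[$(i)$] For every $B$ there is $\delta(B)>0$ such that, if $t_0\in J$, $\|g\|_{\dot H^{s_k}}\le B$ and $\|V(t-t_0)g\|_{S(J)}<\delta(B)$, then there is a unique solution $u\in C(J;\dot H^{s_k})$ with $u(t_0)=g$, $\|u\|_{S(J)}\le2\delta(B)$ and $\|D_x^{s_k}u\|_{L^5_xL^{10}_t}\lesssim B$. In these norms it depends on such data in a Lipschitz way.
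\item[$(ii)$] If $u(t_0)\in H^s$, $s_k\le s\le1$, and $\|u\|_{S(\R)}<\infty$, then $u$ is bounded and continuous in $H^s$, and scatters in $H^s$ in both time directions.
\item[$(iii)$] If $u_0\in H^\infty$, the solution of \eqref{gkdv} belongs to $C(\R;H^\infty)$.
\end{itemize}
\end{theorem}

We also need the local form of the conservation laws. Set
\[
q_m(v)=3v_x^2+\frac{2(k+1)}{k+2}v^{k+2},\qquad q_e(v)=\frac32v_{xx}^2+2(k+1)v^kv_x^2+\frac12v^{2k+2}.
\]
If $(\partial_t+\partial_x^3)v=\partial_x(v^{k+1}+H)$, a direct computation gives
\begin{equation}\label{laws}
\begin{aligned}
(\partial_t+\partial_x^3)v^2&=\partial_xq_m(v)+2vH_x,\\
(\partial_t+\partial_x^3)e(v)&=\partial_xq_e(v)+v_xH_{xx}+v^{k+1}H_x.
\end{aligned}
\end{equation}

Suppose that two smooth integrable densities satisfy
\begin{equation}\label{balance}
(\partial_t+\partial_x^3)\rho_j=\partial_x(q_j+F_j)+R_j,\qquad j=1,2.
\end{equation}
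Let $\gamma$ be bounded and nondecreasing, and differentiate $\iint\gamma(x-y)\rho_1(x)\rho_2(y)\,dx\,dy$ in time. The third derivatives cancel. The contribution of $q_1,q_2$ is
\[
\mathcal D_\gamma=\iint\gamma'(x-y)\big[\rho_1(x)q_2(y)-q_1(x)\rho_2(y)\big]\,dx\,dy.
\]
With $r_j=\|\rho_j\|_{L^\infty_tL^1_x}$ and all norms taken over $\R\times J$, we obtain
\begin{equation}\label{inter}
\begin{aligned}
\Big|\int_J\mathcal D_\gamma\,dt\Big|\le{}&\|\gamma\|_{L^\infty}\big(2r_1r_2+r_2\|R_1\|_{L^1}+r_1\|R_2\|_{L^1}\big)\\
&+\int_J\iint\gamma'(x-y)\big(|\rho_1(x)F_2(y)|+|F_1(x)\rho_2(y)|\big)\,dx\,dy\,dt.
\end{aligned}
\end{equation}

\section{Decoupling of the High Frequencies}\label{high}

Fix $N_0\ge2$, a small $\ep>0$, and positive numbers $(\ep_N)_{N\ge N_0}$ such that
\begin{equation}\label{env}
\ep\le\ep_{N_0},\qquad\sum_{N\ge N_0}\ep_N^2\lesssim\ep^2,\qquad 2^{-s_k/2}\le\frac{\ep_{2N}}{\ep_N}\le2^{s_k/2}.
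\end{equation}
For $N<N_0$ put $\ep_N=\ep_{N_0}(N_0/N)^{1-s_k}$. For every $N$ define
\[
\alpha_N=N^{-s_k}\ep_N,\qquad\theta_N=\Big(\sum_{N'\ge N}\ep_{N'}^2\Big)^{1/2}\lesssim\ep\max\{1,N_0/N\}.
\]
In this section and the next, $u\in C(I;H^\infty)$ is a solution on $I=[0,T]$ which satisfies
\begin{equation}\label{boot}
\E[u_{\le N}(t)]\le2N^2\alpha_N^2\qquad\text{for }t\in I,\ N\ge N_0.
\end{equation}
If $N<N_0$, then $u_{\le N}=P_{\le N}u_{\le N_0}$ and $N\alpha_N=N_0\alpha_{N_0}$. Hence, for all $N$,
\begin{equation}\label{allN}
\E[u_{\le N}]\lesssim N^2\alpha_N^2,\qquad\|u_N\|_{L^2_x}\lesssim\alpha_N,\qquad\tfrac12\alpha_N\le\alpha_{2N}\le2^{-s_k/2}\alpha_N.
\end{equation}

Let $K$ be a large constant, to be fixed in Lemma \ref{onestep}. Choose a real function $\psi\in C_c^\infty(\frac1{16K},16K)$ equal to one on $[\frac1{8K},8K]$, and let $z_N=\psi(D/N)u$. Thus $z_N$ has only positive frequencies. Space-time integrals and norms in this section are over $\R\times I$. Define
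\begin{gather*}
\B_N=\alpha_N^{-4}\sup_h\iint(\tau_hu_N)^2\,e(u_{\le N/K}),\qquad
\W_N=\alpha_N^{-4}\sup_h\iint\big|\partial_x(\overline{z_N}\,\tau_hz_N)\big|^2,\\
\Q_N=\sup_{N'\ge N}(\B_{N'}+\W_{N'}).
\end{gather*}
These numbers are finite because $u$ is smooth. We apply $\|g\|_{L^\infty}^3\lesssim\|g\|_{L^1}\|g'\|_{L^2}^2$ to $g=|z_N|^2$ and use $u_N=2\re P_Nz_N$. This gives
\begin{equation}\label{L6}
\|u_N\|_{L^6_tL^\infty_x}\lesssim\alpha_N\W_N^{1/6}.
\end{equation}

The goal of this section is the following result.

\begin{proposition}[Decoupling]\label{decouple}
There are constants $L$ and $c>0$ such that, if $\ep$ is small enough,
\begin{equation}\label{Qbound}
\Q_{N_0/L}\lesssim1+e^{-c\log^2\ep}N_0^2\,Z(I).
\end{equation}
Moreover, for $t\in I$ and $N\ge N_0$,
\begin{equation}\label{incr}
\big|\E[u_{\le N}(t)]-\E[u_{\le N}(0)]\big|\lesssim\ep^2\,\Q_{N_0/L}\,N^2\alpha_N^2.
\end{equation}
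\end{proposition}

We work at one frequency at a time. The scaling \eqref{scaling} with dyadic $\lambda$ shifts the sequences $\ep_N,\theta_N,\B_N,\W_N$ and preserves \eqref{allN}. We may therefore move the frequency under study to $N=1$. In Lemmas \ref{factors}--\ref{onestep} we assume only \eqref{allN} and $\theta_1\le1$, and we write
\[
\eta=\alpha_1,\qquad\theta=\theta_1\ge\eta,\qquad\Q=\Q_{1/L}.
\]

We use the following letters for absolute values of translates:
\begin{itemize}
\item $U$ for $m(D)u$, with $m\in C_c^\infty(\R)$;
\item $Y$ for $\partial_xm(D)u$, with $m\in C_c^\infty(\R)$;
\item $\zeta$ for $m(D)u$, with $m\in C_c^\infty(\R\setminus\{0\})$.
\end{itemize}
An expression such as $\zeta^2U^k$ denotes a product of such factors, possibly with different multipliers and translations. All estimates are uniform in the translations. The constants and the size of $L$ depend on the multipliers. Only finitely many multipliers will be used, and they depend only on $k$. A function is \emph{of type} $\zeta^aU^b$ if it is bounded by a superposition of such products with integrable weights, as in \eqref{kernel}.

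Since $\|g\|_{L^\infty}^{(k+4)/2}\lesssim\E[g]$, we have
\begin{equation}\label{sup}
\|U\|_{L^\infty}^k\lesssim\eta^{4k/(k+4)}\le\eta^2 .
\end{equation}

\begin{lemma}\label{factors}
We have $\iint\zeta^8\lesssim\eta^8\Q$, $\ \iint\zeta^2U^{k+2}\lesssim\eta^4\Q$, and
\begin{equation}\label{fluxes}
\iint\big(\zeta^3U^{k+1}+\zeta^4U^k+\zeta^2Y^2U^k+\zeta^2U^{2k+2}\big)\lesssim\eta^{14/3}\Q .
\end{equation}
\end{lemma}

\begin{proof}
By the arithmetic-geometric mean inequality we may assume that factors denoted by the same letter are equal. The factor $\zeta$ is bounded by averages of translates of finitely many $|u_N|$, say with $N\ge\nu$. The first estimate thus follows from \eqref{L6} and \eqref{allN}.

Split $u=u_{\le\nu/2K}+u_{>\nu/2K}$ in $U$ and $Y$. This gives $U\le U'+\zeta'$ and $Y\le Y'+\zeta''$, where $\zeta',\zeta''$ are factors of the same kind as $\zeta$. For $N\ge\nu$ we have $u_{\le\nu/2K}=P_{\le\nu/2K}u_{\le N/K}$. Jensen's inequality and the definition of $\B_N$ then give
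\[
\iint\zeta^2\big(Y'^2+U'^{k+2}\big)\lesssim\eta^4\Q .
\]
Since $\zeta^2\zeta'^{k+2}\lesssim\zeta^8+\zeta'^8$, the second estimate follows.

Because $k\ge4$ and $U\lesssim1$,
\[
\zeta^3U^{k+1}\lesssim(\zeta^2U^{k+2})^{5/6}(\zeta^8)^{1/6},\qquad\zeta^4U^k\lesssim(\zeta^2U^{k+2})^{2/3}(\zeta^8)^{1/3}.
\]
H\"older's inequality now bounds the first two terms in \eqref{fluxes}. The other two are bounded using \eqref{sup} and $\zeta^2Y^2U^k\lesssim\eta^2\zeta^2Y'^2+\zeta^2\zeta''^2U^k$.
\end{proof}

The next lemma contains the cancellation on which the argument depends.

\begin{lemma}[Division]\label{division}
Let $n\ge k+2$, and let $b\in C_c^\infty(\R^n\setminus\{0\})$ be symmetric with $b(-\xi)=-b(\xi)$. Then
\[
b[u]=\partial_xF+R,\qquad\|R\|_{L^1}\lesssim\eta^4\Q,
\]
where $F$ is of type $\zeta U^{k+1}$. If $\supp b$ does not meet the coordinate axes, then $F$ is of type $\zeta^2U^k$.
\end{lemma}

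\begin{proof}
\textbf{Step 1.} Fix $\xi^0\in\R^n$ and indices $i\ne j$ with $\xi_i^0\ne0$ and $|\xi_j^0|\le|\xi_i^0|$. Define
\[
\ell_{ij}(\xi)=\begin{cases}\xi_j&\text{if }|\xi_j^0|<|\xi_i^0|/4K,\\ |\xi_i|-|\xi_j|&\text{otherwise.}\end{cases}
\]
This function is linear near $\xi^0$. Suppose that $\xi^0_l\ne0$ for some $l\notin\{i,j\}$. We claim that
\begin{equation}\label{good}
\|(\ell_{ij}b')[u]\|_{L^1}\lesssim\eta^4\Q
\end{equation}
for every smooth $b'$ supported close enough to $\xi^0$.

Apply \eqref{kernel} to $b'$. The factors other than the $i$-th and $j$-th form a product $\zeta U^{n-3}$. Its $L^2$ norm is $O(\eta^2\Q^{1/2})$ by Lemma \ref{factors}, since $2(n-3)\ge k+2$. It remains to prove the same bound for the two factors on which $\ell_{ij}$ acts.

In the first case they give a superposition of translates of $\tau_hu_N\,\partial_xu_{\le N/K}$ with $N\sim|\xi_i^0|$, and we use $\B_N$. In the second case choose $N\le|\xi_i^0|<2N$. Then $\psi(\cdot/N)=1$ near both $|\xi_i^0|$ and $|\xi_j^0|$. Write $z=z_N$ and $y=\tau_hz$. Up to conjugation, we obtain a superposition of translates of $\partial_x(\bar zy)$ if $\xi_i^0\xi_j^0<0$, and of $z_xy-zy_x$ if $\xi_i^0\xi_j^0>0$. Both are controlled by $\W_N$, because
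\[
|z_xy-zy_x|^2=|\partial_x(\bar zy)|^2-\partial_x|z|^2\,\partial_x|y|^2 .
\]
This proves \eqref{good}.

\smallskip
\noindent\textbf{Step 2.} By a finite partition of unity, it is enough to decompose $(\chi b)[u]$, where $\chi$ is supported in a small neighborhood of a point $\xi^0\in\supp b$. Put $\Sigma=\xi_1+\dots+\xi_n$. A symbol $\Sigma b'$, with $b'$ supported near $\xi^0$, contributes a term $\partial_xF$. By \eqref{kernel}, $F$ has one factor $\zeta$ for each nonzero coordinate of $\xi^0$, so it is of the required type. There are three cases.

If $\Sigma(\xi^0)\ne0$, we divide $\chi b$ by $\Sigma$.

If $\Sigma(\xi^0)=0$ and $0<|\xi_j^0|<|\xi_i^0|$ for some $i,j$, then a third coordinate is nonzero and $\ell_{ij}(\xi^0)\ne0$. We divide by $\ell_{ij}$ and use \eqref{good}.

In the remaining case, $\Sigma(\xi^0)=0$ and the nonzero coordinates have the same modulus. Say they are $\xi_1^0,\dots,\xi_{2d}^0$. Half of them are positive, so $-\xi^0$ is a permutation of $\xi^0$. As $b$ is odd and symmetric, it vanishes on the line $\R\xi^0$. Near $\xi^0$ this line is the common zero set of the independent forms $\ell_{12},\dots,\ell_{1n}$. Taylor's formula gives
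\[
\chi b=\sum_{j=2}^n\ell_{1j}b_j,
\]
with $b_j$ smooth and supported near $\xi^0$. Estimate \eqref{good} applies to each term, except when $d=1$ and $j=2$. In that case $\ell_{12}=\pm(\Sigma-\ell_{13}-\dots-\ell_{1n})$, which reduces this term to the previous ones.
\end{proof}

We apply this to the following pairs $(\rho,q)$, where $z=z_1$:
\begin{itemize}
\item[$(a)$] $\big(u_1^2,\,3(\partial_xu_1)^2\big)$, $\ \big(|z|^2,\,3|z_x|^2\big)$ and $\big(\im(\bar zz_x),\,3\im(\bar z_xz_{xx})\big)$;
\item[$(b)$] $\big(e(v),q_e(v)\big)$, with $v=u_{\le\nu}$ and $\nu\in\{1/K,1\}$;
\item[$(c)$] $\big(v^2,q_m(v)\big)$, with $v=u_{\le\nu}$ and $\nu=1$.
\end{itemize}

\begin{lemma}\label{balances}
Each of these pairs satisfies \eqref{balance} with
\[
\|R\|_{L^1}\lesssim\eta^2\theta^2\Q .
\]
The function $F$ is of type $\zeta^2U^k$ in case $(a)$, and of type $\zeta U^{k+1}$ in case $(b)$. In cases $(b)$ and $(c)$, for every interval $J\subset I$,
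\begin{equation}\label{FL1}
\|F\|_{L^1(\R\times J)}\lesssim Z(J)^{\frac{k+1}{k+2}}\sum_{N\ge1/L}\|u_N\|_{L^{k+2}(\R\times I)}.
\end{equation}
Each pair also satisfies \eqref{balance} with $F=0$ and $\|R\|_{L^1}\lesssim Z(I)$.
\end{lemma}

\begin{proof}
Call $(\partial_t+\partial_x^3)\rho-\partial_xq$ the source. In case $(a)$, $\rho$ is a bilinear expression in $u$ whose symmetrized symbol is even and belongs to $C_c^\infty((\R\setminus\{0\})^2)$. The source is twice this expression evaluated at $u$ and $\partial_x(u^{k+1})$. In cases $(b)$ and $(c)$ the source is given by \eqref{laws}, with $H=P_{\le\nu}(u^{k+1})-v^{k+1}$. The last assertion now follows from H\"older's inequality and \eqref{sup}.

For the others, fix $K_1\ge16K^2+4k$ and put $y=u_{\le K_1}$, $w=u_{>K_1}$. In the source we split
\[
u^{k+1}=y^{k+1}+(u^{k+1}-y^{k+1}).
\]

\smallskip
\noindent\textbf{Step 1.} With $y^{k+1}$ in place of $u^{k+1}$, the source is a sum of terms $b[u]$. Here $n\in\{k+2,2k+2\}$, and $b$ is smooth, odd and compactly supported. In case $(a)$, at least two coordinates are nonzero at each point of $\supp b$. In cases $(b)$ and $(c)$, $b$ vanishes near the origin, because the symbol of $P_{\le\nu}(y^{k+1})-v^{k+1}$ does. We symmetrize and apply Lemma \ref{division}. The resulting $F$ satisfies \eqref{FL1} by H\"older's inequality.

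\smallskip
\noindent\textbf{Step 2.} Write
\[
u^{k+1}-y^{k+1}=(k+1)\,w\,u_{\le1}^k+wG,\qquad G=\sum_{j=0}^k\big(u^jy^{k-j}-u_{\le1}^k\big).
\]
The term $wu_{\le1}^k$ has frequencies at least $K_1-2k$, so it does not contribute to the source.

By telescoping, $G$ is a sum over $N\ge2$ of boundedly many products of $u_N$ with $k-1$ functions $u_{\le N'}$, $N'\le N$. Each $u_{\le N'}$ is an average of translates of $u_{\le2N}$. We use Lemma \ref{factors} at frequency $N$, the inequality $2k-2\ge k+2$, and the scale invariance of $\iint u^{2k}$. They show that each product has $L^2$ norm $O(\ep_N^2\Q^{1/2})$. Hence
\[
\|G\|_{L^2}\lesssim\theta^2\Q^{1/2}.
\]

In case $(c)$ we write $2v\,\partial_xP_{\le1}(wG)=\partial_x\big(2vP_{\le1}(wG)\big)-2v_xP_{\le1}(wG)$ and add $2vP_{\le1}(wG)$ to $F$. This function equals $2vP_{\le1}(u^{k+1}-y^{k+1})$, so it satisfies \eqref{FL1}.

In every case, what remains is a sum of terms $g\cdot m(D)(wG)$. Here $m\in C_c^\infty(\R)$, and $g$ is one of $u_1,z,z_x,v_x,v^{k+1}$ or its conjugate. For $N>K_1$, $|g|^2$ is bounded by an average of translates of $e(u_{\le N/K})$, uniformly in $N$. Therefore
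\[
\sup_h\|g\,\tau_hw\|_{L^2}\lesssim\sum_{N>K_1}\alpha_N^2\B_N^{1/2}\lesssim\eta^2\Q^{1/2}.
\]
The Cauchy--Schwarz inequality gives $\|g\cdot m(D)(wG)\|_{L^1}\lesssim\eta^2\theta^2\Q$.
\end{proof}

\begin{lemma}\label{onestep}
If $K$ is large enough and $\theta$ is small enough, then
\[
\B_1+\W_1\lesssim1+\min\big\{\theta^{2/3}\Q,\ \eta^{-2}Z(I)\big\}.
\]
\end{lemma}

\begin{proof}
Denote the right side by $X$. Let $\rho_1$ be as in $(a)$, let $\rho_2$ be as in $(a)$ or $(b)$, and let $\gamma$ be nondecreasing with $\|\gamma\|_{L^\infty}\lesssim1$. Both densities have $L^1_x$ norm $O(\eta^2)$. The products $\rho_1\tau_hF_2$ and $F_1\tau_h\rho_2$ are controlled by \eqref{fluxes}. Using each of the two decompositions of Lemma \ref{balances} in \eqref{inter}, we obtain
\begin{equation}\label{DX}
\Big|\int_I\mathcal D_\gamma\,dt\Big|\lesssim\eta^4X.
\end{equation}

\smallskip
\noindent\textbf{Step 1.} Take $\rho_1=u_1^2$, $\rho_2=e(v)$ with $v=u_{\le1/K}$, and $\gamma=1_{(h,\infty)}$. Then \eqref{DX} gives
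\begin{equation}\label{B1}
3\iint(\tau_h\partial_xu_1)^2e(v)\le\iint(\tau_hu_1)^2q_e(v)+C\eta^4X.
\end{equation}
The function $u_1$ is the convolution of $\partial_xu_1$ with a fixed integrable kernel. So the supremum over $h$ of the left side is at least $c_1\eta^4\B_1$. Similarly, $v_{xx}$ is the convolution of $v_x$ with a kernel of $L^1$ norm $O(1/K)$. So the integral on the right is at most
\[
C_1\big(K^{-2}+\|v\|_{L^\infty}^k\big)\eta^4\B_1 .
\]
The constants $c_1$ and $C_1$ do not depend on $K$. We fix $K$ with $C_1K^{-2}\le c_1/4$. By \eqref{sup}, $C_1\|v\|_{L^\infty}^k\le c_1/4$ when $\theta$ is small. Thus \eqref{B1} yields $\B_1\lesssim X$.

\smallskip
\noindent\textbf{Step 2.} Let $\chi$ be a real Schwartz function with $\chi(0)=1$ and $\supp\widehat\chi\subset[-\frac1{32K},\frac1{32K}]$. Let $\gamma'=\chi(\cdot-h)^2$ and $\gamma(-\infty)=0$. Put $\varrho=|z|^2$, $\mu=\im(\bar zz_x)$, and
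\[
\Psi(x,r)=z(x+r/2)\,\overline{z(x-r/2)},\qquad\Phi=\partial_x\Psi .
\]
Then
\begin{equation}\label{two}
\iint\gamma(x-y)\big[\mu(x)\varrho(y)-\varrho(x)\mu(y)\big]dx\,dy=\iint\gamma(r)\im(\overline\Psi\,\partial_x\Psi)\,dx\,dr.
\end{equation}
Let $\mathcal D$ be the difference of the quantities $\mathcal D_\gamma$ for the pairs $(\mu,\varrho)$ and $(\varrho,\mu)$. It is the derivative of \eqref{two} along the Airy flow. Under that flow $\Psi_t=-\frac14\Psi_{xxx}-3\Psi_{xrr}$. With $\sigma$ the Fourier variable dual to $x$, this gives
\[
\partial_t|\widehat\Psi|^2=6\sigma\,\partial_r\im\big(\overline{\widehat\Psi}\,\partial_r\widehat\Psi\big).
\]
Writing $\Phi^\sharp=\chi(r-h)\Phi$, we conclude that
\[
\mathcal D=-6\iint\gamma'(r)\im(\overline\Phi\,\partial_r\Phi)\,dx\,dr=-6\iint\im\big(\overline{\Phi^\sharp}\,\partial_r\Phi^\sharp\big)\,dx\,dr.
\]
The frequencies of $\Phi^\sharp$ in the variable $r$ lie in $[\frac1{32K},17K]$. By Plancherel's theorem and Bernstein's inequality,
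\[
-\mathcal D\gtrsim\|\Phi^\sharp\|_{L^2_{x,r}}^2\gtrsim\|\Phi(\cdot,h)\|_{L^2_x}^2=\|\partial_x(\bar z\,\tau_hz)\|_{L^2_x}^2 .
\]
Now \eqref{DX} gives $\W_1\lesssim X$.
\end{proof}

The constants are chosen in the following order: first $K$; then $\psi$, $K_1$ and the partitions of unity in Lemma \ref{division}; then $L$; and finally the smallness of $\theta$.

\begin{proof}[Proof of Proposition \ref{decouple}]
Choose $N_1$ with $N_0/N_1\sim\ep^{-1/2}$. For $N\ge N_1$ we have $\theta_N\lesssim\ep^{1/2}$, so Lemma \ref{onestep} applies at every such frequency. For small $\ep$ it gives
\begin{equation}\label{rec}
\Q_N\le C+\ep^{1/4}\Q_{N/L},\qquad N\ge N_1.
\end{equation}
After undoing the scaling, it also gives
\[
\B_N+\W_N\lesssim1+\ep_N^{-2}N^{2-4/k}Z(I)\le1+\ep^{-2}N_0^2Z(I),\qquad N_1\le N\le N_0 .
\]
We use this for $N_1\le N<LN_1$, and we use \eqref{rec} with $N=LN_1$. Since $\Q_{N_1}$ is finite, it follows that
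\[
\Q_{N_1}\lesssim1+\ep^{-2}N_0^2Z(I).
\]
Let $j$ be the largest integer with $L^jN_1\le N_0/L$, so that $j\gtrsim\log(1/\ep)$. Iterating \eqref{rec}, we get $\Q_{N_0/L}\le2C+\ep^{j/4}\Q_{N_1}$. This proves \eqref{Qbound}.

To obtain \eqref{incr}, apply Lemma \ref{balances}$(b)$ with $\nu=1$ at frequency $N$, integrate \eqref{balance} over $\R\times[0,t]$, and use $\theta_N\lesssim\ep$.
\end{proof}

\section{A Polynomial Space-Time Bound}\label{polysec}

\begin{proposition}\label{polyprop}
There is $C_*=C_*(k)$ with the following property. Assume \eqref{env} and \eqref{boot} with $\ep$ small, and suppose that $\|u(0)\|_{L^2}\le1$ and $\Q_{N_0/L}\lesssim1$. Then
\begin{equation}\label{Zbound}
Z(I)+\int_I\|u(t)\|_{L^{k+1}}^{3(k+1)/2}\,dt\le N_0^{C_*}.
\end{equation}
\end{proposition}

In this section $a\prec b$ means $a\le N_0^Cb$ with $C=C(k)$. We put
\[
v=u_{\le N_0},\qquad w=u_{>N_0},\qquad\phi(t)=\|v(t)\|_{L^\infty},\qquad\kappa(t)=\|w(t)\|_{L^{k+1}}^{k+1},
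\]
and extend $\phi$ and $\kappa$ by zero outside $I$. We have $\|v\|_{L^2}\le1$, $\E[v]\prec1$ and $\phi\prec1$.

Let $N\ge N_0/L$ and $p(1-2/q)\ge6$. By \eqref{L6}, \eqref{allN}, and the inequalities of H\"older and Bernstein,
\[
\|u_N\|_{L^p_tL^q_x}\lesssim N^{\frac12-\frac1q-\frac3p}\alpha_N=N^{\frac2k-\frac1q-\frac3p}\ep_N .
\]
Since $k\ge6$, this applies to $(p,q)=(k+2,k+2)$ and to $(p,q)=(\frac32(k+1),k+1)$. In both cases the exponent of $N$ is negative. Hence
\begin{equation}\label{highs}
\sum_{N\ge N_0/L}\|u_N\|_{L^{k+2}(\R\times I)}\prec1,\qquad\|\kappa\|_{L^{3/2}}\prec1 .
\end{equation}
Using $k\ge6$ again, we obtain, for $t\in I$ and $J\subset I$,
\begin{equation}\label{Zphi}
\|u(t)\|_{L^{k+1}}^{k+1}\prec\phi(t)^5+\kappa(t),\qquad Z(J)\prec1+\int_J\phi^6 .
\end{equation}

We will need the following interaction estimate. Its proof is given at the end of the section.

\begin{lemma}\label{morawetz}
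If $J\subset I$ is an interval with $|J|\ge1$, then
\[
\int_J\phi^{2k+8}\prec|J|^{1/3}+Z(J)^{\frac{k+1}{k+2}} .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{polyprop}]
By \eqref{highs} and \eqref{Zphi}, it suffices to show that $\int_I\phi^6\prec1$.

\smallskip
\noindent\textbf{Step 1.} Duhamel's formula, Lemma \ref{linear}$(iii)$ and \eqref{Zphi} give, for $t_0\le t$ in $I$,
\begin{equation}\label{duh}
\phi(t)\le g_{t_0}(t)+N_0^C\int_{t_0}^t\langle t-t'\rangle^{-1/2}\phi(t')^5\,dt',
\end{equation}
where
\[
g_{t_0}(t)=\|V(t-t_0)v(t_0)\|_{L^\infty}+N_0^C\big(\langle\cdot\rangle^{-1/2}*\kappa\big)(t).
\]
Convolution with $\langle t\rangle^{-1/2}$ maps $L^{3/2}$ to $L^6$, by the Hardy--Littlewood--Sobolev inequality. Together with Lemma \ref{linear}$(i)$, this gives $\|g_{t_0}\|_{L^6(\R)}\prec1$. The Lipschitz constant of $g_{t_0}$ is also $\prec1$, because $v$ has bounded frequencies and the derivative of $\langle t\rangle^{-1/2}$ belongs to $L^3$.

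The equation gives $\|\partial_tv\|_{L^\infty_x}\prec1+\kappa$. Therefore
\begin{equation}\label{holder}
|\phi(t)-\phi(t')|\prec|t-t'|^{1/3}\qquad\text{for }t,t'\in I,\ |t-t'|\le1.
\end{equation}

\smallskip
\noindent\textbf{Step 2.} Let $\delta=N_0^{-C_2}$, where $C_2=C_2(k)$ is large. If $\phi\le\delta$ on $[t_0,t]\subset I$, then \eqref{duh} gives
\[
\|\phi\|_{L^6[t_0,t]}\le N_0^{C_1}\big(1+\delta\|\phi\|_{L^6[t_0,t]}^4\big),
\]
with $C_1$ independent of $C_2$. By continuity in $t$,
\begin{equation}\label{quiet}
\phi\le\delta\text{ on an interval }J\subset I\quad\Longrightarrow\quad\|\phi\|_{L^6(J)}\le2N_0^{C_1}.
\end{equation}

For integers $m$ let $I_m=[m,m+1]\cap I$. Call $I_m$ \emph{active} if $\phi\ge\delta$ at one of its points, and let $n(J)$ be the number of active intervals that meet an interval $J\subset I$. From \eqref{quiet} and \eqref{holder}, respectively,
\[
\int_J\phi^6\prec1+n(J),\qquad n(J)\prec1+\int_J\phi^{2k+8}.
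\]
If $|J|\ge1$, then Lemma \ref{morawetz} and \eqref{Zphi} give $n(J)\prec|J|^{1/3}+n(J)^{\frac{k+1}{k+2}}$. It follows that, for every interval $J\subset I$,
\begin{equation}\label{sparse}
n(J)+\int_J\phi^6\prec(1+|J|)^{1/3}.
\end{equation}

\smallskip
\noindent\textbf{Step 3.} Let $\ell$ be a large integer. Call an active interval $I_m$ \emph{initial} if none of $I_{m-\ell},\dots,I_{m-1}$ is active. Suppose that $I_m$ is initial and $m\ge1$, and let $t$ be its first point with $\phi(t)=\delta$. Then $\phi\le\delta$ on $[t-\ell,t]$. We apply \eqref{duh} with $t_0=0$.

For the recent past, H\"older's inequality and \eqref{quiet} give
\[
\int_{t-\ell}^t\langle t-t'\rangle^{-1/2}\phi^5\,dt'\le\delta^{3/2}\big\|\langle\cdot\rangle^{-1/2}\big\|_{L^{12/5}}\|\phi\|_{L^6[t-\ell,t]}^{7/2}\lesssim\delta^{3/2}N_0^{4C_1}.
\]
We fix $C_2$ so large that this contributes at most $\delta/4$ to \eqref{duh}. The choice does not depend on $\ell$.

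For the remote past, \eqref{sparse} gives $\int_{t-2r}^{t-r}\phi^5\prec r^{1/6}r^{5/18}=r^{4/9}$ for $r\ge1$. Summing over $r=2^j\ell$,
\[
\int_{-\infty}^{t-\ell}\langle t-t'\rangle^{-1/2}\phi^5\,dt'\prec\ell^{-1/18}.
\]
We can therefore fix $\ell\prec1$ so that this also contributes at most $\delta/4$. Consequently $g_0(t)\ge\delta/2$. Since the $L^6$ norm and the Lipschitz constant of $g_0$ are $\prec1$, the number of initial intervals is $\prec1$.

The active intervals form chains. Each chain starts with an initial interval, and its consecutive indices differ by at most $\ell$. A chain with $n$ members lies in an interval of length at most $n\ell$. By \eqref{sparse}, $n\prec(n\ell)^{1/3}$, so $n\prec1$. Thus $n(I)\prec1$, and $\int_I\phi^6\prec1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{morawetz}]
Let $\lambda=|J|^{1/3}\ge1$ and $\omega_y(x)=\sech((x-y)/\lambda)$, so that $|\omega_y''|\le\lambda^{-2}\omega_y$. We use \eqref{inter} with
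\[
\rho_1=v^2,\qquad\rho_2=e(v),\qquad\gamma'=\lambda^{-2}\omega_0*\omega_0,\qquad\gamma(-\infty)=0 .
\]
Here $\|\gamma\|_{L^\infty}\lesssim1$ and $\|\gamma'\|_{L^\infty}\lesssim\lambda^{-1}$. Lemma \ref{balances} at frequency $N_0$ and \eqref{highs} give $\|R_j\|_{L^1}\prec1$ and $\|F_j\|_{L^1(\R\times J)}\prec Z(J)^{\frac{k+1}{k+2}}$. Hence
\begin{equation}\label{mor1}
\lambda^{-2}\int_J\int_\R\Gamma(y,t)\,dy\,dt\prec1+\lambda^{-1}Z(J)^{\frac{k+1}{k+2}},
\end{equation}
where
\[
\Gamma=\int\omega_yv^2\int\omega_yq_e(v)-\int\omega_yq_m(v)\int\omega_ye(v).
\]

We bound $\Gamma$ from below by the argument of \cite{T07}, carried out in $L^2(\omega_y\,dx)$. Put
\begin{align*}
a_0&=\int\omega_yv^2,& a_1&=\int\omega_yv_x^2,& a_2&=\int\omega_yv_{xx}^2,\\
b_0&=\int\omega_yv^{k+2},& b_1&=(k+1)\int\omega_yv^kv_x^2,& b_2&=\int\omega_yv^{2k+2},
\end{align*}
and let $\beta=\frac{k+4}{k+2}\le\frac54$, $\beta'=\frac{2(k+1)}{(k+2)^2}\le\frac7{32}$. Since $b_1\ge0$ and $\beta\le2$,
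\begin{equation}\label{gram}
\Gamma\ge\tfrac32(a_0a_2-a_1^2)+\beta(a_0b_1-a_1b_0)+\tfrac12a_0b_2-\beta'b_0^2 .
\end{equation}
Integration by parts shows that
\[
\tilde a_1:=-\int\omega_yvv_{xx}=a_1+O(\lambda^{-2}a_0),\qquad
\tilde b_1:=-\int\omega_yv^{k+1}v_{xx}=b_1+O(\lambda^{-2}b_0).
\]
Replacing $a_1,b_1$ by $\tilde a_1,\tilde b_1$ in \eqref{gram} thus costs $O(\lambda^{-2}(a_0+a_1+b_0)^2)$. The Cauchy--Schwarz inequality for the components of $-v_{xx}$ and $v^{k+1}$ orthogonal to $v$ reads
\[
(a_0\tilde b_1-\tilde a_1b_0)^2\le(a_0a_2-\tilde a_1^2)(a_0b_2-b_0^2).
\]
After the replacement, the sum of the first two terms in \eqref{gram} is therefore at least $-\frac{\beta^2}6(a_0b_2-b_0^2)$. Both $\beta^2/6$ and $\beta'$ are at most $25/96$, so
\begin{equation}\label{mor2}
\Gamma\ge\tfrac15a_0b_2-C\lambda^{-2}(a_0+a_1+b_0)^2 .
\end{equation}

We have $\int(a_0+a_1+b_0)^2\,dy\prec\lambda$. Since $\|v_x\|_{L^2}\prec1$, there is an interval of length $d\le1$, with $\phi^2\prec d$, on which $|v|\ge\phi/2$. Restricting $y$ to the points within distance $\lambda$ of this interval, we find
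\[
\lambda\phi^{2k+8}\prec\int a_0b_2\,dy .
\]
Now \eqref{mor1} and \eqref{mor2} give
\[
\int_J\phi^{2k+8}\prec\lambda+|J|\lambda^{-2}+Z(J)^{\frac{k+1}{k+2}},
\]
which is the desired estimate.
\end{proof}

\section{Scattering}\label{scat}

Both theorems follow from one quantitative statement.

\begin{proposition}\label{quant}
There are $A\ge1$ and $N_*$, depending only on $k$, with the following property. Let $N_0\ge N_*$, and let $u_0\in H^{s_k}(\R)$ satisfy
\begin{equation}\label{hyp}
\|u_0\|_{L^2}\le1,\qquad(1+\|u_0\|_{\dot H^{s_k}})^{k/2}\,\Theta_{N_0}(u_0)\le e^{-A\sqrt{\log N_0}}.
\end{equation}
Then the solution of \eqref{gkdv} is global, $\|u\|_{S(\R)}<\infty$, and $Z(\R)\le2N_0^{C_*}$.
\end{proposition}

\begin{proof}
By the symmetry $(x,t)\mapsto(-x,-t)$ it is enough to consider $t\ge0$. With $c$ as in \eqref{Qbound}, choose $A\ge1$ such that $cA^2\ge C_*+3$. Put $\ep=e^{-A\sqrt{\log N_0}}$, which is small if $N_*$ is large.

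\smallskip
\noindent\textbf{Step 1.} Let $u^{(n)}$ be the global smooth solution with data $P_{\le2^n}u_0$. The Gagliardo--Nirenberg inequality $\|g\|_{L^{k+2}}^{k+2}\lesssim\|g\|_{\dot H^{s_k}}^k\|g_x\|_{L^2}^2$ gives
\[
\E[P_{\le N}u^{(n)}(0)]\le N^{2-2s_k}c_N^2,\qquad c_N:=C(1+\|u_0\|_{\dot H^{s_k}})^{k/2}N^{s_k-1}\|\partial_xP_{\le N}u_0\|_{L^2}.
\]
By Plancherel's theorem and \eqref{hyp}, $\sum_{N\ge N_0}c_N^2\lesssim\ep^2$. The sequence
\[
\ep_N=\ep\Big(\frac{N_0}N\Big)^{s_k/2}+\sum_{N'\ge N_0}\min\Big\{\frac N{N'},\frac{N'}N\Big\}^{s_k/2}c_{N'},\qquad N\ge N_0,
\]
therefore satisfies \eqref{env}, and $\E[P_{\le N}u^{(n)}(0)]\le N^2\alpha_N^2$ for $N\ge N_0$.

Suppose that $u^{(n)}$ satisfies \eqref{boot} and $Z(I)\le N_0^{C_*+1}$ on $I=[0,T]$. Since $e^{-c\log^2\ep}=N_0^{-cA^2}$, estimate \eqref{Qbound} gives $\Q_{N_0/L}\lesssim1$. Then \eqref{incr} improves the constant $2$ in \eqref{boot} to $3/2$, and Proposition \ref{polyprop} gives $Z(I)\le N_0^{C_*}$.

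The function $\sup_{N\ge N_0}(N\alpha_N)^{-2}\E[P_{\le N}u^{(n)}(t)]$ is continuous in $t$, because $u^{(n)}\in C(\R;H^1)$ and $N\alpha_N\to\infty$. A continuity argument now shows that \eqref{boot} and \eqref{Zbound} hold for $u^{(n)}$ on $[0,\infty)$. In particular, for all $n$ and $t\ge0$,
\begin{equation}\label{tight}
\|u^{(n)}(t)\|_{L^2}\le1,\qquad\|u^{(n)}_{>N}(t)\|_{\dot H^{s_k}}\lesssim\theta_N\quad\text{for }N\ge N_0 .
\end{equation}
Thus $\|u^{(n)}(t)\|_{\dot H^{s_k}}\le B$ for some $B$ independent of $n$ and $t$.

\smallskip
\noindent\textbf{Step 2.} As $\theta_N\to0$, Lemma \ref{linear}$(ii)$ allows us to fix $N$ so that
\begin{equation}\label{tail}
\|V(t)g_{>N}\|_{S(\R)}<\delta(B)/2
\end{equation}
for every $g$ obeying the bounds in \eqref{tight}. For such $g$, the function $V(t)g_{\le N}$ is bounded in $L^4_xL^\infty_t\cap L^\infty_{x,t}$ by a constant depending on $N$. Hence $\|V(t)g_{\le N}\|_{S(J)}\le C(N)|J|^{2/5k}$.

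It follows that Theorem \ref{local}$(i)$ applies to every $u^{(n)}$ on all intervals of a fixed length. By Lipschitz dependence, $u^{(n)}$ converges on each bounded interval to a solution $u$ with data $u_0$. So $u$ is defined on $[0,\infty)$. It inherits \eqref{tight} and, by Fatou's lemma, \eqref{Zbound} with $I=[0,\infty)$.

\smallskip
\noindent\textbf{Step 3.} For $t\ge t_0\ge0$, Duhamel's formula and Lemma \ref{linear}$(iii)$ give
\[
\|V(t-t_0)u_{\le N}(t_0)\|_{L^\infty}\le\|V(t)P_{\le N}u_0\|_{L^\infty}+CN^2\int_0^\infty\langle t-t'\rangle^{-1/2}\|u(t')\|_{L^{k+1}}^{k+1}\,dt'.
\]
The first term tends to zero as $t\to\infty$, by dispersion and density. So does the second, since it is the convolution of an $L^3$ function with an $L^{3/2}$ function. We combine this with Lemma \ref{linear}$(i)$ and the inequality
\[
\|g\|_S\le\|g\|_{L^5_xL^{10}_t}^{4/k}\|g\|_{L^\infty_{x,t}}^{1-4/k}.
\]
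It follows that $\|V(t-t_0)u_{\le N}(t_0)\|_{S([t_0,\infty))}\to0$ as $t_0\to\infty$. In view of \eqref{tail}, Theorem \ref{local}$(i)$ applies on $[t_0,\infty)$ for large $t_0$. Hence $\|u\|_{S([0,\infty))}<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{endpoint}]
Apply \eqref{scaling} with $\lambda=\max\{1,\|u_0\|_{L^2}\}^{1/s_k}$. The rescaled data $\tilde u_0$ satisfy
\[
\|\tilde u_0\|_{L^2}\le1,\qquad\|\tilde u_0\|_{\dot H^{s_k}}=\|u_0\|_{\dot H^{s_k}},\qquad\Theta_N(\tilde u_0)=\Theta_{N/\lambda}(u_0).
\]
Since $\Theta_N$ is nonincreasing in $N$, condition \eqref{dini} implies that $\tilde u_0$ satisfies \eqref{hyp} for arbitrarily large dyadic $N_0$. The result follows from Proposition \ref{quant} and Theorem \ref{local}$(ii)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Rescale in the same way. By \eqref{thetas}, $\tilde u_0$ satisfies \eqref{hyp} for some $N_0$ with
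\[
N_*\le N_0\le C(1+\|u_0\|_{H^s})^C,\qquad C=C(k,s).
\]
Proposition \ref{quant} and Theorem \ref{local}$(ii)$ give global existence, boundedness and scattering in $H^s(\R)$. The bound $Z(\R)\le2N_0^{C_*}$ becomes \eqref{poly} after undoing the scaling.
\end{proof}

\end{document}
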